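\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Lk}{\operatorname{Lk}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\G}{\Gamma}
\newcommand{\s}{\sigma}
\newcommand{\e}{\varepsilon}
\newcommand{\EE}{\mathbb{E}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Surface subgroups for polygonal complexes of large girth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gromov asked whether every one-ended hyperbolic group contains a surface subgroup. We answer this question for two families of $2$--complexes whose links have large girth. The first consists of the finite triangular complexes with at least $1+\e$ times as many faces as edges, whose links have at most $N$ edges and girth at least $C_\e\log\log N$. No symmetry, expansion or randomness is assumed. The second consists of the complexes of $k$--gons without free edges whose links are vertex- or edge-transitive, of any size and valence, and of girth at least $10^4$. In particular, every nondegenerate polygon of finite groups with small enough angles contains a surface subgroup. Many of these groups have property (T). The proof combines non-backtracking random walks, linear programming duality, and covers of surfaces.
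\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a simply connected polygonal complex, and let $\G$ be a group acting properly and cocompactly on $X$, such as a uniform lattice in $\Aut(X)$. If every vertex link has girth at least $7$, then $X$ has a $\CAT(-1)$ metric and $\G$ is word-hyperbolic. Gromov asked whether a one-ended hyperbolic group must have a \emph{surface subgroup}, by which we mean a copy of $\pi_1(S)$ for a closed orientable surface $S$ of genus at least two. Here we construct such subgroups when the girth of the links is large.

Futer and Thomas \cite[Corollary 1.3]{FT12} settled the question for uniform lattices in Bourdon's building $I_{p,v}$ with $p\geq 6$. They built one lattice containing a surface subgroup, and reached all the others through Haglund's commensurability theorem \cite{H06}. When the faces are triangles, such tools are missing. The group $\G$ may have Kazhdan's property (T) \cite{BS97}, in which case it neither splits nor is cubulated. One cannot count on finite covers either, since hyperbolic groups need not be residually finite \cite{O26}.

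A complex is \emph{$k$--gonal} if all of its faces have $k$ sides, and \emph{triangular} if $k=3$. We call a finite graph \emph{homogeneous} if each component is either vertex-transitive, or bipartite with a group of automorphisms acting transitively on each part. All Cayley graphs and all edge-transitive graphs are homogeneous.

\begin{maintheorem}
There is an absolute constant $C$ for which the following hold.
\begin{enumerate}
\item\label{i:general} \emph{Arbitrary links.} Let $0<\e<1$ and $N\geq16$. Let $Y$ be a finite connected triangular complex with $F\geq1$ faces and at most $(1-\e)F$ edges. Suppose that every link has at most $N$ edges and has girth at least
\[ C\e^{-1}\log(\e^{-1}\log N). \]
Then $\pi_1(Y)$ contains a quasiconvex surface subgroup.
\item\label{i:homogeneous} \emph{Homogeneous links.} Let $k\geq3$, and let $X$ be a simply connected $k$--gonal complex in which every edge lies in at least two faces. Suppose that every link is homogeneous and has girth at least $10^4$. Then every group acting properly and cocompactly on $X$ contains a quasiconvex surface subgroup.
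\end{enumerate}
\end{maintheorem}

A graph with $N$ edges and valence at least $3$ can have girth of order $\log N$, and part \eqref{i:general} asks only for the logarithm of this. The links may be irregular and may have cut vertices. If every edge lies in at least four faces, one can take $\e=1/4$. In part \eqref{i:homogeneous} the group may have torsion, the links may vary from vertex to vertex, and their symmetries need not extend to $X$.

Part \eqref{i:general} applies to small cancellation groups, since a lower bound $q$ on the girth of the Whitehead graph is a form of the condition $T(q)$.

\begin{corollary}[Small cancellation groups]\label{c:presentations}
For all $\e>0$ and $\ell\geq3$ there is a constant $C'$ with the following property. Let $\G$ have a finite presentation with $n\geq16$ generators and at least $(1+\e)n$ relators, of lengths between $3$ and $\ell$. If the Whitehead graph has girth at least $C'\log\log n$, then $\G$ contains a quasiconvex surface subgroup.
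\end{corollary}

Part \eqref{i:homogeneous} applies to the polygons of groups of Gersten and Stallings \cite{S91}.

\begin{corollary}[Polygons of finite groups]\label{c:polygons}
Consider a $k$--gon of finite groups, $k\geq3$, in which the face group is a proper subgroup of each edge group. If all Gersten--Stallings angles are at most $2\pi/10^4$, then its fundamental group contains a quasiconvex surface subgroup.
\end{corollary}

Lubotzky, Manning and Wilton \cite{LMW19} defined \emph{generalized triangle groups} as the peripherally finite Dehn fillings of a certain free group along three free subgroups. They showed that arbitrarily long fillings can have property (T).

\begin{corollary}\label{c:LMW}
Every generalized triangle group of \cite{LMW19} given by a sufficiently long filling contains a quasiconvex surface subgroup.
\end{corollary}

Gromov's question was previously answered for Coxeter groups \cite{GLR04}, closed hyperbolic $3$--manifolds \cite{KM12}, other uniform lattices of rank one \cite{H15,KR25}, graphs of free groups with cyclic edge groups \cite{C08,W18}, and random groups \cite{CW15}. As far as we know, the earlier hyperbolic Kazhdan groups for which it was answered are lattices in Lie groups, random groups, or specially constructed examples. We do not settle the question in general. Section \ref{s:relationships} describes what is left open and compares our result with the preprint \cite{CLO14}.

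The Main Theorem is proved in Section \ref{s:proof}. We look for a surface whose vertex links are \emph{convex cycles} in the links of $X$, since such a surface is locally convex. A subgraph of a link is \emph{resolvable} if some nonnegative combination of its convex cycles contains every path of length $22$ exactly as often as the non-backtracking random walk does. (See Definitions \ref{d:convex} and \ref{d:resolvable}.) In Section \ref{s:gluing} we prove:

\begin{theorem}\label{t:gluing}
Let $\G$ act properly and cocompactly on a simply connected $k$--gonal complex $X$ whose links have girth at least $10^4$. Let $Z$ be a nonempty $\G$--invariant union of faces, each edge of which lies in at least two faces of $Z$. Suppose that $\Lk(x,Z)$ is resolvable in $\Lk(x,X)$ for every vertex $x$ of $Z$. Then $Z$ contains a plane which is convex in $X$, and on which a surface subgroup of $\G$ acts freely and cocompactly.
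\end{theorem}

The hypothesis concerns one link at a time, so it remains to solve a problem about finite graphs. In Section \ref{s:walks} we show that homogeneous graphs of large girth are resolvable, as are graphs of large girth with a very weak form of expansion. For part \eqref{i:general} of the Main Theorem, we obtain this expansion by deleting faces.

Finding surfaces by solving linear gluing equations is the method of Calegari \cite{C08}, Kim--Wilton \cite{KW12} and Wilton \cite{W18}, and using mixing to solve them goes back to Kahn--Markovic \cite{KM12}. If vertex neighborhoods are simply glued along edges, the faces usually close up with branching, which can destroy injectivity. We avoid this by first assembling the faces into surfaces of positive genus, so that a covering lemma of Neumann \cite{N01} applies. The graph theory borrows the idea of passing to weak expanders from Koml\'os--Szemer\'edi \cite{KS96}, and that of discarding degenerate closed walks from work on rainbow cycles \cite{J23,JLMY24}.

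\section{Background}\label{s:background}

Section \ref{ss:links} fixes our conventions. Section \ref{ss:convex} gives the criterion for injectivity, and Section \ref{ss:covers} records the facts about covers and group actions that we use when gluing.

\subsection{Links and walks}\label{ss:links}

A polygonal complex is a $2$--dimensional cell complex whose faces are polygons with at least three sides, attached combinatorially. The link $\Lk(x,X)$ has a vertex for each end of an edge at $x$ and an edge for each corner of a face at $x$. Its girth is the least length of a circuit, loops and double edges included. All actions are combinatorial.

Suppose that $X$ is simply connected and $k$--gonal, with links of girth at least $7$. We give each face the metric of a regular hyperbolic $k$--gon with angles of one radian, which exists because $1<\pi/3$. As $7>2\pi$, the link condition shows that $X$ is $\CAT(-1)$ \cite[Chapter II.5]{BH99}. In particular, the faces of $X$ are embedded.

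Throughout, a \emph{walk} in a graph is a directed edge path \emph{without backtracking}. A \emph{closed walk} does not backtrack at its base point either. We often use the following fact: in a graph of girth at least $g$, two distinct walks with the same initial vertex and the same terminal vertex have total length at least $g$.

\subsection{Convex cycles}\label{ss:convex}

Let $L$ be a graph of girth at least $7$, with path metric $d_L$.

\begin{definition}\label{d:convex}
A \emph{convex cycle} in $L$ is a nontrivial closed walk $(v_i)_{i\in\mathbb Z/\ell}$, taken up to change of base point, such that $d_L(v_i,v_j)\geq4$ whenever $i$ and $j$ are at cyclic distance at least $4$.
\end{definition}

Convex cycles are directed, and they are embedded.

\begin{lemma}\label{l:convex}
Let $X$ be as in Section \ref{ss:links}, and let $S$ be a connected $k$--gonal surface without boundary. A combinatorial map $S\to X$ which takes each link isomorphically onto a convex cycle is an isometric embedding.
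\end{lemma}

\begin{proof}
Let $\gamma$ be a convex cycle in a link. If a walk of length at most $3$ has both ends on $\gamma$, then these ends are also joined by an arc of $\gamma$ of length at most $3$. By the girth bound, the walk is that arc. Hence every geodesic of length less than $\pi$ between points of $\gamma$ lies in $\gamma$. The map on links therefore preserves distances truncated at $\pi$, so $S\to X$ is isometric near each vertex. It is also isometric near the other points, since adjacent faces have distinct images. A locally isometric map from a complete connected length space to a $\CAT(0)$ space is an isometric embedding \cite[Proposition II.4.14]{BH99}.
\end{proof}

\subsection{Covers and free actions}\label{ss:covers}

The next lemma is a form of \cite[Lemma 3.2]{N01}. Covers need not be connected.

\begin{lemma}\label{l:extend}
Let $\Sigma$ be a compact oriented surface, each component of which has positive genus and nonempty boundary. Let $B\to\partial\Sigma$ be a cover of constant finite degree whose monodromy around each boundary circle is an even permutation. Then this cover extends to a cover of $\Sigma$.
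\end{lemma}

\begin{proof}
We may assume that $\Sigma$ is connected. Its fundamental group has a presentation with the single relator $\prod[a_i,b_i]\prod c_j$, where the $c_j$ are the boundary loops. Send the $c_j$ to the given monodromies, and send $a_i,b_i$ to the identity for $i\geq2$. Every even permutation is a commutator in the symmetric group \cite{O51}, so $a_1$ and $b_1$ can be assigned so that the relation holds.
\end{proof}

Let $\Omega$ be a $\G$--set with finite stabilizers and finitely many orbits. We will use two observations, both checked one orbit at a time.
\begin{enumerate}
\item[(F1)] Let $m\colon\Omega\to\mathbb Z_{\geq0}$ be invariant, with $m(\omega)$ divisible by $|\G_\omega|$. Then some free $\G$--set maps equivariantly to $\Omega$ with fibers of size $m(\omega)$.
\item[(F2)] If two free $\G$--sets map equivariantly to $\Omega$, with fibers of the same finite size over each point, then there is an equivariant bijection between them over $\Omega$.
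\end{enumerate}

\section{Weights and the construction of surfaces}\label{s:gluing}

This section proves Theorem \ref{t:gluing}. We define resolvability in Section \ref{ss:weights}. In Section \ref{ss:model} we assemble the faces of $Z$ into a surface with all of its vertices on the boundary, and in Section \ref{ss:wheels} we close up a cover of this surface.

\subsection{Weights}\label{ss:weights}

Let $L$ be a finite graph of girth at least $10^4$, and let $K\subset L$ be a subgraph with all degrees at least $2$. The \emph{weight} of a walk $p=(v_0,\dots,v_n)$ in $K$, where $n\geq1$, is
\[ \mu(p)=\prod_{i=1}^{n-1}\frac1{\deg_K(v_i)-1}. \]
The extensions of $p$ by one edge at a given end have total weight $\mu(p)$. Up to scale, $\mu$ is the law of the stationary non-backtracking random walk.

\begin{definition}\label{d:resolvable}
The subgraph $K$ is \emph{resolvable} in $L$ if there are numbers $w(\gamma)\geq0$, indexed by the convex cycles of $L$ which lie in $K$, such that
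\begin{equation}\label{e:resolve}
\sum_{\gamma\supset p}w(\gamma)=\mu(p)
\end{equation}
for every walk $p$ of length $22$ in $K$.
\end{definition}

Summing over extensions shows that \eqref{e:resolve} then holds for all lengths from $1$ to $22$.

For the rest of this section, let $X$, $Z$ and $\G$ be as in Theorem \ref{t:gluing}. Write $d(e)\geq2$ for the number of faces of $Z$ containing an edge $e$ of $Z$. The equations \eqref{e:resolve} have rational coefficients, so they have a nonnegative rational solution in each link. After averaging over vertex stabilizers, we may take $w$ to be rational and $\G$--invariant.

\subsection{A surface with boundary}\label{ss:model}

Choose a polygon with vertices $P_0,\dots,P_{m-1}$, where $m\geq6$, divided into $k$--gons as follows.
\begin{itemize}
\item If $k\geq6$, take a single $k$--gon.
\item If $k=4$ or $5$, take a $(2k-2)$--gon with the diagonal $P_0P_{k-1}$.
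\item If $k=3$, take a hexagon with the diagonals $P_0P_2$, $P_0P_3$ and $P_0P_4$.
\end{itemize}
Glue the four sides from $P_0$ to $P_4$ in the pattern $aba^{-1}b^{-1}$. This identifies $P_0,\dots,P_4$ and gives an oriented one-holed torus $R_0$, all of whose vertices lie on the boundary. One vertex has $s$ corners, where $s\in\{5,7,11\}$. The other $n=m-5\geq1$ vertices have one corner each. Put $n_1=n$ and $n_s=1$.

In $R_0$ and its covers, we direct the link of each vertex from the outgoing boundary edge to the incoming one.

\begin{lemma}\label{l:R}
There are a surface $R$ with a free cocompact $\G$--action, an invariant covering $R\to R_0$, an equivariant combinatorial map $R\to Z$, and an integer $M\geq1$ with the following properties. The link of each vertex of $R$ maps to a walk. Moreover, each walk $p$ of length $a\in\{1,s\}$ in a link of $Z$ arises from exactly $Mn_a\mu(p)$ vertices of $R$.
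\end{lemma}

\begin{proof}
The dual graph of the universal cover $\widetilde R_0$ is a tree. We identify a finite subtree $B$ with the corresponding union of faces. A \emph{chart} on $B$ is a combinatorial map $\alpha\colon B\to Z$ taking faces with a common edge to distinct faces. Its weight is
\[ \mu(\alpha)=\prod_e\frac1{d(\alpha(e))-1}, \]
the product being over the interior edges of $B$. If a face is added to $B$ across an edge $e$, then $\alpha$ has exactly $d(\alpha(e))-1$ extensions. Thus the extensions of $\alpha$ to any larger subtree have total weight $\mu(\alpha)$.

For a face $\tau$ of $R_0$, let $B(\tau)$ be the ball of radius $10$ about a lift of $\tau$. We identify the balls about different lifts by deck transformations. The charts on $B(\tau)$ form a $\G$--set with finite stabilizers and finitely many orbits. By (F1), for sufficiently divisible $M$ there is a free $\G$--set $A_\tau$ mapping to it with fibers of size $M\mu(\alpha)$. Take one copy of $\tau$ for each element of $A_\tau$, and map it to $Z$ by its chart.

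Let $e$ be an interior edge of $R_0$, with faces $\tau$ and $\tau'$ on its two sides. Using adjacent lifts, form $B(e)=B(\tau)\cap B(\tau')$. Both $A_\tau$ and $A_{\tau'}$ map by restriction to the charts on $B(e)$, and both have fibers of size $M\mu(\beta)$ over a chart $\beta$. By (F2), we may glue the copies of $\tau$ to those of $\tau'$ along $e$, equivariantly, so that glued copies have charts which agree on $B(e)$. Doing this for every $e$ gives $R$.

Now fix a vertex of $R_0$ with $a\leq11$ corners, and let $\tau_1,\dots,\tau_a$ be the fan of faces around a lift. The vertices of $R$ above it correspond to the elements of $A_{\tau_1}$. The whole fan lies in every $B(\tau_i)$, so the successive charts around such a vertex all agree on the fan. Hence the map $R\to Z$ is given there by the first chart. Finally, charts on the fan correspond bijectively to walks $p$ of length $a$ in links of $Z$, and the weights agree. So each $p$ arises $M\mu(p)$ times above each of the $n_a$ vertices of $R_0$ with $a$ corners.
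\end{proof}

We will need to cut convex cycles into arcs that are links of vertices of $R$.

\begin{lemma}\label{l:cut}
Let $\ell\geq506$. The ways of cutting a directed cycle of length $\ell$ into arcs of lengths $1$ and $s$ can be given rotation-invariant, nonnegative rational weights with the following property. For each vertex $v$ and all $a,b\in\{1,s\}$, the cuttings in which an arc of length $a$ ends at $v$ and an arc of length $b$ begins at $v$ have total weight $n_an_b$.
\end{lemma}

\begin{proof}
To a cutting we associate the numbers of consecutive pairs of arcs of lengths $(1,1)$, $(s,s)$ and $(1,s)$. The number of pairs $(s,1)$ equals the last of these. It suffices to write $(n^2,1,n)$ as a nonnegative rational combination of such vectors, since we may then sum over the $\ell$ rotations.

Repeating the block $(1,s,s)$ as often as possible, and filling the remainder with arcs of length $1$, gives $(\rho,i,i)$ with $\rho\leq2s\leq i$. Doing the same with the block $(1,s)$ gives $(\rho',0,j)$ with $\rho'\leq s\leq j$. Combining these with coefficients $1/i$ and $(n-1)/j$ gives $(u,1,n)$ with $u\leq n\leq n^2$. Now add a multiple of $(\ell,0,0)$, which comes from the cutting into single edges.
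\end{proof}

\subsection{Closing up}\label{ss:wheels}

A \emph{wheel} is a cyclic sequence of vertices of $R$, all with the same image in $Z$, whose walks concatenate to a convex cycle $\gamma$. It determines a cutting of $\gamma$. We define the weight of the wheel to be the product of $w(\gamma)$, the weight of this cutting, and one factor $1/(Mn_a\mu(p))$ for each arc $p$, where $a$ is the length of $p$. By Lemma \ref{l:R}, this amounts to choosing a vertex of $R$ for each arc uniformly and independently. These weights are rational and $\G$--invariant, and there are finitely many orbits of wheels.

Call an ordered pair $(\s,\s')$ of boundary edges of $R$ \emph{admissible} if $\s$ and $\s'$ map to the same edge of $Z$ in opposite directions, and the faces containing them map to distinct faces. If $c'$ follows $c$ in a wheel, then the incoming edge at $c$ and the outgoing edge at $c'$ form an admissible pair. We call this a \emph{junction} of the wheel.

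\begin{lemma}\label{l:balance}
If $(\s,\s')$ is an admissible pair over an edge $e$, then the wheels having it as a junction have total weight $1/(M^2(d(e)-1))$. The wheels containing a given vertex of $R$ have total weight $(n+1)/M$.
\end{lemma}

\begin{proof}
Let $p$ and $p'$ be the walks at the head of $\s$ and at the tail of $\s'$, of lengths $a$ and $b$. By admissibility $pp'$ is a walk, and its length is at most $22$. By \eqref{e:resolve} and Lemma \ref{l:cut}, the first total is
\[ \frac{n_an_b\sum_{\gamma\supset pp'}w(\gamma)}{Mn_a\mu(p)\cdot Mn_b\mu(p')}
=\frac{\mu(pp')}{M^2\mu(p)\mu(p')}=\frac1{M^2(d(e)-1)}. \]

The walks of a fixed length which begin with a given directed edge have total weight $1$. So by Lemma \ref{l:R}, exactly $M(n+1)$ vertices of $R$ have a walk beginning with that edge. Hence each $\s$ is the first entry of exactly $(d(e)-1)M(n+1)$ admissible pairs. Summing over these pairs gives the second total.
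\end{proof}

\begin{proof}[Proof of Theorem \ref{t:gluing}]
Rescale the weights so that the weight of each wheel is an integer multiple of twice the order of its stabilizer. By (F1) there is a free $\G$--set $\mathcal W$ of copies of wheels, with these multiplicities. Let $\mathcal J$ be the set of junctions of these copies. It maps equivariantly to the set of admissible pairs, on which $\G$ acts freely. By Lemma \ref{l:balance}, the fibers over $(\s,\s')$ and $(\s',\s)$ have the same even size. So the finite set $\G\backslash\mathcal J$ has a fixed-point-free involution covering the exchange of $\s$ and $\s'$. It lifts uniquely to an equivariant involution $j\mapsto j^*$ of $\mathcal J$ covering this exchange.

Define a directed graph $B$ whose vertices are the pairs $(W,c)$ with $W\in\mathcal W$ and $c$ a vertex in $W$. Suppose that $j$ is a junction of $W$ over $(\s,\s')$, and that $j^*$ belongs to $W^*$. Then $W$ contains the head of $\s$ and $W^*$ contains the tail of $\s$. Add an edge $e_j$ from $(W^*,\text{tail of }\s)$ to $(W,\text{head of }\s)$, and map it to $\s$. Each vertex of $B$ has one incoming and one outgoing edge. Thus $B\to\partial R$ is an equivariant cover, and its degree is constant by Lemma \ref{l:balance}.

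Replace $\mathcal W$, $\mathcal J$ and $B$ by two disjoint copies of themselves. Then the cover $\G\backslash B\to\partial(\G\backslash R)$ has even monodromy around every circle. Each component of $\G\backslash R$ is a finite cover of a one-holed torus, so has positive genus. By Lemma \ref{l:extend}, the cover extends over $\G\backslash R$. Pulling back gives an equivariant finite cover $R'\to R$ with $\partial R'=B$.

Now glue each $e_j$ to $e_{j^*}$, reversing direction. The result is an oriented surface $S$ without boundary, with an equivariant map $S\to Z$. The gluing identifies exactly those vertices $(W,c)$ which have the same $W$. Thus the vertices of $S$ are the elements of $\mathcal W$, and their links map isomorphically onto the corresponding convex cycles. The action of $\G$ on $S$ is cocompact. It is free because $\G$ acts freely on $R'$ and on $\mathcal W$, and no $j$ lies in the orbit of $j^*$.

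By Lemma \ref{l:convex}, each component of $S$ embeds in $X$ as a convex plane. Its stabilizer acts on it freely, with quotient a closed orientable locally $\CAT(-1)$ surface. This stabilizer is therefore a surface subgroup.
\end{proof}

\section{Random walks and convex cycles}\label{s:walks}

We now prove two criteria for resolvability, Propositions \ref{p:expander} and \ref{p:homogeneous}. Sections \ref{ss:tilts}--\ref{ss:mixing} prepare for both. The letters $C$ and $c$ denote positive absolute constants, which may change from line to line.

A graph is \emph{$t$--branching} if all degrees are at least $2$, and among any $t$ consecutive vertices of a walk there is one of degree at least $3$. Throughout this section, $L$ is a finite graph of girth at least $g\geq10^4$, and $K\subset L$ is a connected $t$--branching subgraph with $m$ edges. For a set $U$ of vertices of $K$, let $\vol U$ be the sum of their degrees in $K$, and let $\partial U$ be the set of edges of $K$ leaving $U$. The \emph{Cheeger constant} of $K$ is
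\[ \kappa=\min\{\,|\partial U|/\vol U \ :\ 0<\vol U\leq m\,\}. \]

\subsection{Flows and tilts}\label{ss:tilts}

We call walks of length $21$ in $K$ \emph{states}, and walks of length $22$ \emph{transitions}. A transition $p$ leads from its initial state $p^-$ to its terminal state $p^+$. A \emph{flow} is a real function $\nu$ on transitions such that, for every state $u$,
\[ \sum_{p^+=u}\nu(p)=\sum_{p^-=u}\nu(p). \]
We write $\nu(u)$ for this common value. The function $\mu$ is a flow. So is the indicator function of the transitions in a convex cycle $\gamma\subset K$, which we also denote by $\gamma$. Put
\[ \|\nu\|=\max_p\frac{|\nu(p)|}{\mu(p)},\qquad \langle f,\nu\rangle=\sum_pf(p)\nu(p). \]
A \emph{tilt} is a flow $\nu$ with $\|\nu-\mu\|\leq1/5$.

\begin{lemma}\label{l:dual}
Suppose that $K$ is not resolvable in $L$. Then there are a tilt $\nu$ and a function $f$ on transitions such that
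\[ \sum_p\mu(p)|f(p)|=1,\qquad\langle f,\nu\rangle\leq-\tfrac15, \]
and $\langle f,\gamma\rangle\geq0$ for every convex cycle $\gamma$ of $L$ lying in $K$. Both $\nu$ and $f$ can be chosen invariant under the automorphisms of $L$ which preserve $K$.
\end{lemma}

\begin{proof}
The convex cycles generate a closed convex cone in the space of flows, and this cone misses $\mu$. So some linear functional on flows is nonnegative on the cone and negative on $\mu$. Average it over the automorphisms, and scale it to have norm $1$. Extend it, with the same norm, to all functions on transitions, and average again. This gives $f$. There is a flow $\eta$ with $\|\eta\|\leq1$ and $\langle f,\eta\rangle=-1$, which may also be averaged. Take $\nu=\mu+\eta/5$.
\end{proof}

A tilt $\nu$ defines a Markov chain on states, which takes the transition $p$ from $p^-$ with probability $P(p)=\nu(p)/\nu(p^-)$. We think of the chain as extending a walk one edge at a time. Write $\bar\nu$ for $\nu$ scaled to have total mass $1$; it is stationary for this chain. If the walk currently ends at a vertex of degree $d$, then each possible next edge has probability at most
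\begin{equation}\label{e:step}
\frac32\cdot\frac1{d-1}.
\end{equation}
The same is true of the time-reversed chain, which extends a walk backwards.

\subsection{Conflicts}\label{ss:conflicts}

A \emph{conflict} in a walk $(v_i)$ is a pair $(i,j)$ with $j-i\geq7$ and $d_L(v_i,v_j)\leq6$. We call $j-i$ its \emph{lag}. By the girth bound, every lag is at least $g-6$.

Put $h=\lfloor g/3\rfloor$. Given a tilt, let $\theta$ be the largest probability of any particular extension of a state by $h-6$ edges, forwards or backwards. By \eqref{e:step},
\begin{equation}\label{e:theta}
\theta\leq(3/4)^{\lfloor(h-6)/t\rfloor}.
\end{equation}

\begin{lemma}\label{l:conflict}
Extend a given walk of length at least $21$ using the chain. If the position $j$ is at least $h$ steps beyond the end of the given walk, then for each $i$ the probability that $(i,j)$ is a conflict is at most $\theta$. The corresponding statement holds for backward extensions.
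\end{lemma}

\begin{proof}
We may assume that $j-i\geq g-6\geq h$. Condition on the walk up to position $j-h$, which determines $v_i$. Consider two extensions by $h$ edges which both end within distance $6$ of $v_i$, and suppose that they separate $l$ edges before the end. Their endpoints are joined by a walk of length $2l\leq2h$ and by a geodesic of $L$ of length at most $12$. Since $2h+12<g$, these coincide, so $l\leq6$. Thus all such extensions have the same first $h-6$ edges.
\end{proof}

Note that this estimate does not involve the degrees of $L$, and that it covers shortcuts through $L\smallsetminus K$.

\subsection{Mixing}\label{ss:mixing}

The chain may be periodic, so we run it in continuous time. Let $H_\tau=e^{-\tau(I-P)}$ be the transition matrix after a Poisson number of steps with mean $\tau$.

\begin{lemma}\label{l:mixing}
For every tilt $\nu$, all states $u,u'$, and all $\tau\geq Ct^2\kappa^{-2}\log m$,
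\[ |H_\tau(u,u')-\bar\nu(u')|\leq\tfrac1{20}\bar\nu(u'). \]
In particular, the chain is irreducible.
\end{lemma}

\begin{proof}
We prove a Poincar\'e inequality, first for directed edges and then for states.

Let $\Psi$ be a function on the directed edges of $K$. For a vertex $v$ of degree $d$, put
\[ \mathcal E_v=\frac1{d-1}\sum\bigl(\Psi(e)-\Psi(e')\bigr)^2, \]
summing over the walks $ee'$ with middle vertex $v$, and put $\mathcal E=\sum_v\mathcal E_v$. Suppose that $d\geq3$. These pairs form a graph on the $2d$ directed edges at $v$, namely $K_{d,d}$ minus a perfect matching. Its normalized second eigenvalue is $1/(d-1)\leq1/2$. Hence, if $\Xi(v)$ is the mean of $\Psi$ over these $2d$ edges, then $\sum(\Psi(e)-\Xi(v))^2\leq2\mathcal E_v$.

The vertices of degree at least $3$ cut $K$ into paths of length at most $t$. For such a path, from $v$ to $v'$, list cyclically the value $\Xi(v)$, the values of $\Psi$ along the path, the value $\Xi(v')$, and the values of $\Psi$ along the reversed path. Let $Q$ be the sum of the squares of the consecutive differences in this list. Any two entries differ by at most $2\sqrt{tQ}$, and the sum of $Q$ over all the paths is at most $2\mathcal E$. Set $\Xi=\Xi(v)$ on the interior vertices of the path. Then
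\[ \sum_{\text{edges }ab}\bigl(\Xi(a)-\Xi(b)\bigr)^2\leq8t\mathcal E,\qquad
\sum_{\text{directed }e}\bigl(\Psi(e)-\Xi(\text{tail of }e)\bigr)^2\leq16t^2\mathcal E. \]
Cheeger's inequality \cite[Chapter 2]{C97} gives a constant $\xi$ such that $\sum\deg(v)(\Xi(v)-\xi)^2$ is at most $2\kappa^{-2}$ times the first sum. Therefore
\begin{equation}\label{e:edges}
\sum_e(\Psi(e)-\xi)^2\leq Ct^2\kappa^{-2}\mathcal E.
\end{equation}

Next, let $(e_i)$ be the stationary non-backtracking random walk, and let $U_i$ be the state $(e_{i-20},\dots,e_i)$. Given a function $\Phi$ on states, put
\[ \delta=\|\Phi(U_1)-\Phi(U_0)\|_2,\qquad\Psi(e)=\EE[\Phi(U_{21})\mid e_0=e]. \]
By the Markov property, $\Psi(e_0)=\EE[\Phi(U_{21})\mid U_0]$. Thus $\|\Phi(U_0)-\Psi(e_0)\|_2\leq21\delta$, and so $\|\Psi(e_1)-\Psi(e_0)\|_2\leq43\delta$. Together with \eqref{e:edges}, this gives $\Var\Phi(U_0)\leq Ct^2\kappa^{-2}\delta^2$. Since $\bar\nu$ and $\bar\mu$ agree up to a factor $3/2$, we obtain
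\[ \Var_{\bar\nu}\Phi\leq Ct^2\kappa^{-2}\sum_p\bar\nu(p)\bigl(\Phi(p^+)-\Phi(p^-)\bigr)^2. \]

The last sum, evaluated at $H_\tau\Phi$, equals $-\frac d{d\tau}\Var_{\bar\nu}(H_\tau\Phi)$. Hence $H_\tau$ has norm at most $e^{-c\tau\kappa^2/t^2}$ on the functions of mean zero in $L^2(\bar\nu)$, and
\[ \left|\frac{H_\tau(u,u')}{\bar\nu(u')}-1\right|\leq\frac{e^{-c\tau\kappa^2/t^2}}{\sqrt{\bar\nu(u)\bar\nu(u')}}. \]
Every state has $\bar\nu(u)\geq m^{-22}$, so the lemma follows.
\end{proof}

\subsection{Weakly expanding graphs}\label{ss:expander}

If the chain mixes before it is likely to have a conflict, then most of its loops are convex.

\begin{prop}\label{p:expander}
If $g\geq Ct\log(t\kappa^{-1}\log m)$, then $K$ is resolvable in $L$.
\end{prop}

\begin{proof}
Suppose not, and take $f$ and $\nu$ from Lemma \ref{l:dual}. Choose $T=Ct^2\kappa^{-2}\log m$ so that Lemma \ref{l:mixing} applies at time $T/3$. Give a closed walk with transitions $p_1,\dots,p_l$ the weight
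\[ e^{-T}\frac{T^{l-1}}{(l-1)!}\prod_{i=1}^lP(p_i), \]
which does not depend on the base point. The closed walks with $p_1=p$ correspond to the trajectories of the continuous-time chain which start at $p^+$ and are at $p^-$ at time $T$. Their total weight is $P(p)H_T(p^+,p^-)$, which is within $\bar\nu(p)/20$ of $\bar\nu(p)$.

We claim that the non-convex ones have total weight at most $\bar\nu(p)/20$. A non-convex closed walk has two vertices at distance at most $3$ in $L$ whose positions are at cyclic distance at least $4$, hence at least $g-3$. Each of them is the last vertex of the state of the chain at some time in $[0,T]$. One of the three open thirds of $[0,T]$ contains neither of these two times. Delete the part of the trajectory in that third. What remains is a walk which extends $p$ in both directions and has a conflict.

Fix the third, and sum over the deleted part. This contributes a factor $H_{T/3}(u,u')\leq2\bar\nu(u')$, where $u$ and $u'$ are the states at the two ends of the third. The factor $\bar\nu(u')$ turns the probability of the last part of the trajectory into $\bar\nu(p^-)$ times its probability under the reversed chain started at $p^-$. So this third accounts for weight at most $2\bar\nu(p)q$. Here $q$ is the probability of a conflict when $p$ is extended independently forwards and backwards, by Poisson numbers of steps with means at most $T$.

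Let $p$ occupy the positions $0,\dots,22$. Since $g-6>2h+22$, a conflict $(i,j)$ has $j\geq22+h$ or $i\leq-h$. By Lemma \ref{l:conflict}, each pair of positions is a conflict with probability at most $\theta$. The expected number of pairs is at most $CT^2$, so $q\leq CT^2\theta$. By \eqref{e:theta} and the hypothesis on $g$, we have $q\leq1/120$. This proves the claim.

Let $\nu'$ be the sum of the convex cycles in $K$ with the above weights, multiplied by the total mass of $\nu$. We have shown that $|\nu'(p)-\nu(p)|\leq\nu(p)/10$ for all $p$, so $\|\nu'-\nu\|<1/5$. Then
\[ 0\leq\langle f,\nu'\rangle\leq\langle f,\nu\rangle+\|\nu'-\nu\|<0, \]
a contradiction.
\end{proof}

\subsection{Homogeneous graphs}\label{ss:homogeneous}

In a homogeneous graph, the chain may have many conflicts before it mixes. However, it mixes quickly modulo automorphisms, and Lemma \ref{l:dual} asks us for only one convex cycle.

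\begin{prop}\label{p:homogeneous}
A homogeneous graph $L$ with all degrees at least $2$ and girth at least $10^4$ is resolvable in itself.
\end{prop}

\begin{proof}
We may assume that $L$ is connected. If $L$ is a circuit, give each of its two directions weight $1$. Otherwise the largest degree is some $D\geq3$, and every edge has an endpoint of degree $D$. We take $K=L$, $t=2$ and $g=10^4$, so that $h=3333$. At a vertex of degree $D$, the bound \eqref{e:step} is at most $D^{-1/4}$. Hence
\begin{equation}\label{e:thetaD}
\theta\leq D^{-415}.
\end{equation}

Suppose that $L$ is not resolvable, and take invariant $f$ and $\nu$ from Lemma \ref{l:dual}. Rescale $f$ so that $\sum\bar\mu(p)|f(p)|=1$. Then the mean $a=\langle f,\bar\nu\rangle$ is at most $-1/6$. By homogeneity, each orbit of directed edges contains at least a fraction $1/(2D)$ of all directed edges. So each orbit of transitions has $\bar\mu$--mass at least $1/(2D^{22})$, and $\bar\nu$--mass at least $1/(3D^{22})$. In particular, $|f|\leq2D^{22}$. Put
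\[ \Lambda=D^{72},\qquad b=(60\Lambda)^2,\qquad T=50\Lambda b. \]
A \emph{block} is a sequence of $b$ steps of the chain. It is \emph{negative} if the sum of $f$ over its transitions is at most $-b/12$.

\medskip\noindent\emph{Step 1: from any state, the next block is negative with probability at least $15/16$.}
The chain descends to an irreducible chain on the orbits of states, of which there are at most $3D^{22}$. Suppose that this quotient chain can step from $x$ to $y$. The mean return time to $x$ is $1/\bar\nu(x)$, so the mean time to reach $x$ from $y$ is at most $1/(\bar\nu(x)P(x,y))\leq3D^{22}$. Thus all mean hitting times in the quotient are at most $9D^{44}$.

Fix an orbit $O$. Let $\psi(u)$ be the expected sum of $f-a$ over the transitions taken from the state $u$ until the chain first lies in $O$. Then $|\psi|\leq36D^{66}$. Given $p^-$, the quantity
\[ f(p)-a+\psi(p^+)-\psi(p^-) \]
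has mean zero. For $p^-\notin O$ this follows by conditioning on the first step. For $p^-\in O$ it says that $f-a$ has expected sum zero over an excursion from $O$, which holds because $a$ is the stationary mean. These quantities are therefore martingale increments, and they are bounded by $\Lambda$. By Chebyshev's inequality, their sum over a block is at most $4\Lambda\sqrt b$ with probability at least $15/16$. In that case the sum of $f$ is at most $-b/6+5\Lambda\sqrt b=-b/12$.

\medskip\noindent\emph{Step 2: there is an infinite walk made of negative blocks, with no conflict of lag at most $T$.}
Call such a conflict \emph{short}. Call a finite walk \emph{safe} if, with probability at least $9/10$, it has no short conflict after a random block is added. In particular, a safe walk has no short conflict itself. By \eqref{e:thetaD},
\[ bT\theta\leq50\cdot60^4D^{-55}<1/100. \]
A single state is safe, by Lemma \ref{l:conflict} and the fact that lags are at least $g-6\geq21+h$.

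Now add two random blocks to a safe walk. Since $b\geq h$, Lemma \ref{l:conflict} shows that a short conflict has its later position in the second block with probability less than $1/100$. By Markov's inequality, the conditional probability of this, given the first block, exceeds $1/10$ with probability at most $1/10$. The first block creates a short conflict with probability at most $1/10$, and fails to be negative with probability at most $1/16$. So every safe walk extends by a negative block to a safe walk. Induction completes Step 2.

\medskip\noindent\emph{Step 3: closing the walk.}
Since $L$ is finite, the walk $(v_l)$ of Step 2 has a conflict. Choose a conflict $(i,j)$ of least lag, so that $j-i>T$. By minimality, $d_L(v_i,v_{j-1})$ and $d_L(v_{i+1},v_j)$ are at least $7$. So a geodesic $\beta$ from $v_j$ to $v_i$ has length $6$, and $(v_i,\dots,v_j)$ followed by $\beta$ is a closed walk $\gamma$.

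We check that $\gamma$ is convex. If not, two of its vertices are at distance at most $3$ in $L$ and at cyclic distance at least $g-3$. They cannot both lie on $\beta$. By minimality, they cannot both lie on $(v_i,\dots,v_j)$. So one is some $v_l$, and the other lies on $\beta$, within distance $3$ of $v_i$ or $v_j$. Then $(i,l)$ or $(l,j)$ is a conflict of smaller lag, which is impossible.

All but $27$ of the transitions of $\gamma$ are consecutive transitions of the walk. These consist of at least $48\Lambda$ complete blocks and fewer than $2b$ further transitions. Hence
\[ \langle f,\gamma\rangle\leq-4\Lambda b+2\Lambda b+27\Lambda<0. \]
This contradicts the choice of $f$.
\end{proof}

\section{Proof of the Main Theorem}\label{s:proof}

In Section \ref{ss:pruning} we find a subcomplex to which Proposition \ref{p:expander} applies. Section \ref{ss:existence} then proves the Main Theorem, and Section \ref{ss:corollaries} proves its corollaries.

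\subsection{Deleting faces}\label{ss:pruning}

Some deletion is unavoidable, since a separating edge of a link lies on no embedded cycle. We use the excess of faces over edges to show that something survives.

\begin{prop}\label{p:pruning}
Let $0<\e<1$, and let $Y$ be a finite triangular complex with $F\geq1$ faces and at most $(1-\e)F$ edges. Put
\[ t=\lceil6/\e\rceil,\qquad\kappa_0=\frac\e{18\log_2(2N)}, \]
and suppose that every link has at most $N$ edges and girth greater than $t$. Then there is a nonempty union of faces $Y'\subset Y$ such that every component of every link of $Y'$ is $t$--branching, with Cheeger constant at least $\kappa_0$.
\end{prop}

\begin{proof}
Start with the union of all faces. Repeatedly apply the first available move below, computing links in the union of the remaining faces.
\begin{enumerate}
\item[(a)] If a link has a vertex of degree $1$, delete the face with a corner at that vertex.
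\item[(b)] If a walk in a link has $t$ consecutive vertices of degree $2$, delete one face with a corner at the first of them.
\item[(c)] If a set $U$ of vertices in a component of a link has at most half the volume of that component, and $|\partial U|<\kappa_0\vol U$, delete every face with a corner in $\partial U$.
\end{enumerate}
Each move deletes a face, so the process stops. The links then have the required properties, and we need only show that some face remains.

Let $\Delta$ be the number of remaining faces minus the number of edges of $Y$ which lie in them. Initially $\Delta\geq\e F$. Deleting a face lowers $\Delta$ by at most $1$. Move (a) does not lower $\Delta$, since it also removes an edge.

In move (b), the $t$ vertices are distinct by the girth bound, so they are ends of at least $t/2$ edges of $Y$. The moves of type (a) which follow remove all of these vertices, one after another. Thus move (b) occurs at most $2F/t\leq\e F/3$ times.

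In move (c), charge $\kappa_0$ to each half-edge of the link at a vertex of $U$. The total charge exceeds the number of faces deleted. If a charged half-edge survives, the volume of its component has at least halved. So each of the $6F$ half-edges is charged at most $\log_2(2N)$ times. Hence the moves of type (c) delete at most $\e F/3$ faces in all.

At the end $\Delta\geq\e F/3>0$, so some face remains.
\end{proof}

\subsection{Existence of surface subgroups}\label{ss:existence}

\begin{proof}[Proof of the Main Theorem]
For \eqref{i:general}, choose $C$ large enough that the girth is greater than $t$, is at least $10^4$, and is at least the bound of Proposition \ref{p:expander} for $t$, $\kappa_0$ and $N$. This is possible because
\[ t\log(t\kappa_0^{-1}\log N)=O\bigl(\e^{-1}\log(\e^{-1}\log N)\bigr). \]
Let $Y'$ be given by Proposition \ref{p:pruning}. By Proposition \ref{p:expander}, each component of each link of $Y'$ is resolvable in the corresponding link of $Y$. Hence so is each link of $Y'$. Now apply Theorem \ref{t:gluing} to $\G=\pi_1(Y)$, with $X$ the universal cover of $Y$ and $Z$ the preimage of $Y'$.

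For \eqref{i:homogeneous}, Proposition \ref{p:homogeneous} shows that Theorem \ref{t:gluing} applies with $Z=X$.

In both cases the surface subgroup acts cocompactly on a convex subset of $X$, so it is quasiconvex.
\end{proof}

\subsection{The corollaries}\label{ss:corollaries}

\begin{proof}[Proof of Corollary \ref{c:presentations}]
The Whitehead graph is the link in the presentation complex. It is a simple graph on $2n$ vertices, so has at most $2n^2$ edges. Triangulate the faces by diagonals. This subdivides the link, and at most triples its number of edges. It also leaves the difference between the numbers of faces and edges unchanged. If there are $r$ relators, this difference is at least $\e r/(1+\e)$, while there are at most $\ell r$ triangles. So part \eqref{i:general} of the Main Theorem applies, with $N=6n^2$ and with $\e/(\ell(1+\e))$ in place of $\e$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:polygons}]
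Let $V$ be a vertex group, $A$ and $B$ the adjacent edge groups, and $Q$ the face group. The link in the local development has vertex set $V/A\sqcup V/B$ and edge set $V/Q$, and the Gersten--Stallings angle is $2\pi$ divided by its girth. This link is homogeneous, has all degrees at least $2$, and has girth at least $10^4$. The polygon of groups is thus negatively curved, hence developable \cite[Theorem II.12.28]{BH99}. Its fundamental group acts properly and cocompactly on a simply connected $k$--gonal complex with these links, and part \eqref{i:homogeneous} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:LMW}]
In \cite[Sections 2--3]{LMW19}, each peripheral group $P$ acts freely on a regular tree $\mathcal T$, with the two color classes as its orbits of vertices. A filling is given by a finite index normal subgroup $P'$ of each $P$. When the graphs $P'\backslash\mathcal T$ have girth at least $7$, the filled group acts properly and cocompactly on a simply connected triangular complex with these graphs as links. The action of $P/P'$ shows that they are homogeneous. Only finitely many conjugacy classes of $P$ have translation length less than $10^4$, so for sufficiently long fillings the girth is at least $10^4$. Now apply part \eqref{i:homogeneous}.
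\end{proof}

\section{Relationships with earlier work and open cases}\label{s:relationships}

Section \ref{ss:earlier} compares the Main Theorem with the closest earlier statements, and Section \ref{ss:open} describes its limits.

\subsection{Relationships with earlier work}\label{ss:earlier}

The preprint of Constantine, Lafont and Oppenheim \cite{CLO14} also starts from an excess of faces over edges. It asserts that a finite locally $\CAT(0)$ polygonal complex, with at least two vertices and at least as many faces as edges, has a surface subgroup (possibly of genus one). The argument represents a homology class by a surface whose links are immersed in those of the complex, and infers that the map is a local isometry. This inference is not valid, because an immersed cycle need not be convex. For example, a branched cover of a hyperbolic surface has immersed links but is not injective on $\pi_1$. We do not use that assertion. Part \eqref{i:general} of the Main Theorem proves a statement of the same kind for large girth.

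A weaker question, due to Gromov and Whyte, asks whether an infinite hyperbolic group in which every subgroup of infinite index is free must be a free group or a surface group. Wilton \cite{W24} answered it for cubulated groups. The Main Theorem answers it for the groups in part \eqref{i:general}, with no cubulation hypothesis. Indeed, $Y$ is aspherical and $\chi(Y)>0$, so the surface subgroup has infinite index.

Calegari and Walker \cite{CW15} obtain the equidistribution needed for their gluing equations from the randomness of the relators. In our setting the complex is fixed and arbitrary, and the only randomness is that of walks in its links.

\subsection{Open cases}\label{ss:open}

We do not know whether the dependence on $N$ in part \eqref{i:general} can be removed, even when the number of faces at each edge is bounded. It enters because the loops in Proposition \ref{p:expander} must mix before they are likely to have a conflict. We have not tried to optimize the constant $10^4$. The method does need long cycles, so it says nothing about thick Fuchsian buildings, whose links have girth at most $16$.

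\end{document}
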